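\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{oss}{Remark}[section]
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Sp{\mathbb{S}}
\def\1{\mathbf{1}}
\def\bq{\mathbf{q}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Crt}{Crt}
\DeclareMathOperator{\He}{He}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{\sc Gaussian Fluctuations for the Number of\\ Critical Points of the Spherical $p$-Spin Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We count the critical points of the spherical pure $p$-spin Hamiltonian that lie below a given energy. For every $p\geq 3$ and every energy above the ground state, we determine the asymptotic variance of this count and prove a multivariate central limit theorem as the dimension diverges. The proof shows that the count is governed by its projections onto the first two Wiener chaoses, which are explicit functions of the low-degree spherical harmonic components of the Hamiltonian. In particular, the count concentrates around its mean at all these energies for all $p\geq3$. We deduce central limit theorems for the number of real eigenvectors of a Gaussian symmetric tensor and for the number of deep local minima.
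\end{abstract}

\section{Introduction}

This paper describes the fluctuations of the number of critical points of the {\bf spherical pure $p$-spin model}, the Gaussian homogeneous polynomial of degree $p$ on a sphere of large dimension $N$. The mean of this number grows exponentially and was computed by Auffinger, Ben Arous and \v{C}ern\'y \cite{ABC13}, following Fyodorov \cite{Fy04}. Subag \cite{Su17} proved that the count is asymptotic to its mean at low energies. Subag and Zeitouni \cite{SZ21} extended this to all energies above the ground state when $p\geq32$, and in \cite{SZ17} they found a Poisson limit at the ground state. See \cite{Su26} for a survey, and \cite{CLS26,KM26} for recent work on non-Gaussian disorder at the exponential scale. To our knowledge, neither the order of the variance nor the limit law of the fluctuations has been determined at any energy above the ground state.

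\smallskip

We settle both questions, for all $p\geq 3$ and all such energies. The fluctuations are Gaussian. Their relative size is an explicit negative power of $N$, which depends on the parity of $p$ and on the sign of the energy. The restriction $p\geq32$ in the concentration theorem is thereby removed.

\smallskip

The strategy is the one used by Peccati and Vidotto \cite{PV20} for nodal sets of random waves, building on \cite{KL01,MPRW16,NPR19}: expand a Kac--Rice functional in Wiener chaos, simplify the lowest projections by integration by parts, and show that one projection carries the whole variance. In those works the dimension is fixed, and higher chaoses are controlled by the spatial decay of correlations. Here the Hessians at two orthogonal points can even share a row. We replace spatial decay by an inequality for rotation-invariant tensors (Lemma \ref{l:inv}), and combine it with the two-point Kac--Rice analysis initiated in \cite{Su17}. Related high-dimensional results are the concentration theorem of \cite{Su23} for polynomial systems, and the Gaussian limit of \cite{BKL02} for the high-temperature free energy of the Ising $p$-spin model.

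\smallskip

\noindent{\bf Some conventions.} We write $X^{[q]}$ for the projection of $X$ onto the $q$th Wiener chaos (see \cite[Chapter 2]{NP12}), $\He_k$ for the monic Hermite polynomials, and $\phi$ for the standard Gaussian density. A GOE matrix has off-diagonal variance $1$ and diagonal variance $2$. Constants $c,C>0$ depend only on $p$ and the energy $u$, and any further dependence is shown by a subscript. All estimates are for $N$ large.

\smallskip

\noindent{\bf Plan.} Section \ref{s:model} defines the model, Section \ref{s:main} states the results, and Section \ref{s:app} gives two applications. The proofs are in Section \ref{s:proofs}. They use estimates on GOE determinants that are proved in Appendix \ref{s:goe}.

\section{The model}\label{s:model}

Fix $p\geq3$. Let $n=N-1$, let $\Sp$ be the unit sphere of $\R^N$, and let $\sigma$ be its uniform probability measure. Let $T$ be a standard Gaussian vector in the space of symmetric tensors $\mathrm{Sym}^p(\R^N)\subset(\R^N)^{\otimes p}$, and put
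$$
f(x)=\langle T,x^{\otimes p}\rangle,\qquad\text{so that}\qquad \E[f(x)f(y)]=(x\cdot y)^p,\quad x,y\in\Sp .
$$
The usual Hamiltonian is $H_N(\sqrt N x)=\sqrt N f(x)$. For $u\in\R\cup\{\infty\}$ we study
$$
\Crt_N(u)=\#\{x\in\Sp:\nabla f(x)=0,\ f(x)\leq u\sqrt N\},\qquad Z_N(u)=\frac{\Crt_N(u)}{\E\Crt_N(u)} .
$$
Set
$$
\gamma=\sqrt{\frac p{p-1}},\qquad \kappa=\frac12-\frac{\gamma^2}4=\frac{p-2}{4(p-1)},\qquad \omega(x)=\frac x2-\sgn(x)\sqrt{\Big(\frac{x^2}4-1\Big)_+}\,.
$$
The {\bf complexity} is the function $\theta$ on $(-\infty,0]$ with $\theta(0)=\frac12\log(p-1)$ and
$$
\theta'(u)=\gamma\,\omega(\gamma u)-u=-2\kappa u+\gamma\sqrt{(\gamma^2u^2/4-1)_+}\,.
$$
Its unique zero $-E_0$ is the {\bf ground state energy}, and $-E_\infty=-2/\gamma$ is the {\bf threshold energy}. Since $\theta(u)\leq\frac12\log(p-1)-\kappa u^2$,
\begin{equation}\label{e:uth}
2\kappa u^2<\log(p-1)\qquad\text{for } u\in(-E_0,0].
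\end{equation}

We also use the decomposition $f=\sum_jf_j$ into {\bf spherical harmonics} of degrees $j=p,p-2,\dots$. The $f_j$ are independent. With norms taken in $L^2(\sigma)$ and $v_j=\E\|f_j\|^2$, the variable $d_j\|f_j\|^2/v_j$ is chi-squared with $d_j\sim N^j/j!$ degrees of freedom. We have $t^p=\sum_jv_jP_j(t)$, where $P_j$ are the Gegenbauer polynomials with $P_j(1)=1$, and $N^{j/2}P_j(y/\sqrt N)\to\He_j(y)$. Hence, for $j=p-2k$,
\begin{equation}\label{e:vj}
v_j\sim\frac{p!}{j!\,2^kk!}\,N^{-k},\qquad \Var\|f_j\|^2\sim\alpha_j^2N^{-p},\qquad \alpha_j=\frac{\sqrt2\,p!}{\sqrt{j!}\;2^kk!}\,.
\end{equation}
Let $\mathcal J=\{j\in\{1,\dots,p\}:j\equiv p \bmod 2\}$ and
$$
\xi_{j}=\frac{\|f_j\|^2-v_j}{\sqrt{\Var\|f_j\|^2}}\quad(j\in\mathcal J),\qquad \zeta=\frac{f_0}{\sqrt{v_0}}\quad(p\text{ even}).
$$
These variables are independent, and each converges in law to a standard Gaussian as $N\to\infty$.

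\section{Main results}\label{s:main}

\subsection{Multivariate CLTs}

We first recall what is known. Only part (i) is used in our proofs.

\begin{thm}[See \cite{ABC13,Su17,SZ21}]\label{t:known}
{\rm (i)} For every $u\in\R\cup\{\infty\}$, $N^{-1}\log\E\Crt_N(u)\to\theta(u\wedge0)$.

{\rm (ii)} $Z_N(u)\to1$ in probability if $u\in(-E_0,-E_\infty)$, and also if $u>-E_0$ and $p\geq32$.
\end{thm}

For $u\leq 0$ define
\begin{equation}\label{e:cj}
c_j(u)=\frac12\Big(u-\frac{(p-j)\,\omega(\gamma u)}{\sqrt{p(p-1)}}\Big)^2+\frac{j(j-1)}{2p(p-1)}\big(1-\gamma u\,\omega(\gamma u)\big)-\frac j{2p}\,.
\end{equation}
In particular,
\begin{equation}\label{e:nondeg}
c_j(0)=-\frac{j(p-j)}{2p(p-1)},\qquad c_p(u)=-\frac12\,u\,\theta'(u)>0\quad(u<0).
\end{equation}
We write $X_N\approx Y_N$ when $\E[(X_N-Y_N)^2]\to0$.

\begin{thm}[\bf Fluctuations of the number of critical points]\label{t:main}
Let $p\geq3$ and $u\in(-E_0,\infty]$.
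\begin{itemize}
\item[\rm(a)] If $p$ is odd, or if $u>0$, then
$$
N^{\frac p2-1}\big(Z_N(u)-1\big)\approx\sum_{j\in\mathcal J}\alpha_j\,c_j(u\wedge0)\,\xi_j .
$$
\item[\rm(b)] If $p$ is even and $u<0$, then
$$
N^{\frac{p-2}4}\big(Z_N(u)-1\big)\approx-\sqrt{(p-1)!!}\;\theta'(u)\,\zeta .
$$
\item[\rm(c)] If $p$ is even and $u=0$, then
$$
N^{\frac p4}\big(Z_N(0)-1\big)\approx-\sqrt{(p-2)(p-3)!!/\pi}\;\zeta-2\,\1_{\{p=4\}}\,\xi_2 .
$$
\end{itemize}
\end{thm}

By \eqref{e:nondeg}, none of the right-hand sides vanishes. The next statement follows at once.

\begin{cor}\label{c:clt}
For every $p\geq3$ and $u\in(-E_0,\infty]$, $Z_N(u)\to1$ in $L^2$. For any $u_1,\dots,u_k\in(-E_0,\infty]$, the vector
$$
\Big(\frac{\Crt_N(u_i)-\E\Crt_N(u_i)}{\sqrt{\Var\Crt_N(u_i)}}\Big)_{1\leq i\leq k}
$$
converges in law to a centred Gaussian vector with unit variances. The limiting covariances and the asymptotics of $\Var Z_N(u)$ are obtained from Theorem \ref{t:main} by treating $\zeta$ and the $\xi_j$ as independent standard Gaussians.
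\end{cor}

\begin{oss}
In \cite{PV20} the limit is an independently scattered measure. Here it has finite rank: at most $\lfloor p/2\rfloor+1$ Gaussian variables drive the counts at all energies. For even $p$, the relative variance drops from order $N^{1-p/2}$ at negative energies to order $N^{2-p}$ for the total count, because the first chaos vanishes. This is the analogue of Berry's cancellation for nodal lengths \cite{Be02}.
\end{oss}

\subsection{A reduction result}

The main step towards Theorem \ref{t:main} is the following estimate.

\begin{thm}\label{t:red}
For every $p\geq3$ and $u\in(-E_0,\infty]$,
$$
\E\Big[\big(Z_N(u)-1-Z_N(u)^{[1]}-Z_N(u)^{[2]}\big)^2\Big]\leq C\big(N^{1-\frac p2}\log N\big)^3 .
$$
\end{thm}

\section{Application to tensor eigenvectors and local minima}\label{s:app}

\subsection{Real eigenvectors}

A real {\bf eigenvector} of $T$ is a line $\R x$ such that $T(x,\dots,x,\cdot)$ is parallel to $x$. The number of these lines is $R_N=\frac12\Crt_N(\infty)$. The complex count is given in \cite{CS13}, and $\E R_N$ is studied in \cite{Br19}. Theorem \ref{t:main}(a) gives the following.

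\begin{cor}
For every $p\geq3$, $N^{p/2-1}(R_N/\E R_N-1)$ converges in law, with convergence of the variance, to a centred Gaussian of variance
$$
\sigma_p^2=\sum_{j\in\mathcal J}\Big(\frac{\alpha_j\,j(p-j)}{2p(p-1)}\Big)^2 .
$$
For example, $\sigma_3^2=1/2$ and $\sigma_4^2=4$.
\end{cor}

\subsection{Deep local minima}

\begin{cor}
Let $u\in(-E_0,-E_\infty)$, and let $\mathrm{Min}_N(u)$ count the local minima of $f$ with $f\leq u\sqrt N$. Then $\mathrm{Min}_N(u)/\E\,\mathrm{Min}_N(u)-1$, scaled as in Theorem \ref{t:main}, has the same Gaussian limit as $Z_N(u)-1$.
\end{cor}

\begin{proof}
By \eqref{e:jet} below, a critical point of height at most $u\sqrt N$ is a local minimum unless a GOE matrix of size $n$ has an eigenvalue at most $\gamma u\sqrt N$. As $\gamma u<-2$, this event has probability at most $e^{-cN}$. The Kac--Rice formula, Cauchy--Schwarz and Lemma \ref{l:goe}(i) then give $\E[\Crt_N(u)-\mathrm{Min}_N(u)]\leq e^{-cN}\E\Crt_N(u)$. Markov's inequality concludes the proof.
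\end{proof}

\section{Proofs of main results}\label{s:proofs}

We treat $u\in(-E_0,0]$ and $u=\infty$. The remaining case is reduced to these at the end of Section \ref{ss:red}. Put $B=(-\infty,s_0]$ with $s_0=u\sqrt N$ if $u\leq0$, and $B=\R$, $s_0=0$ if $u=\infty$. In both cases $|s|\geq|s_0|$ on $B$. We write $Z=Z_N(u)$.

\subsection{Chaotic projections of fixed order}

For $x\in\Sp$ and $v,v'\perp x$, set
$$
g(x)\cdot v=\sqrt p\,\langle T,x^{\otimes(p-1)}\otimes v\rangle,\qquad G(x)(v,v')=\sqrt{p(p-1)}\,\langle T,x^{\otimes(p-2)}\otimes v\otimes v'\rangle .
$$
Then $f(x)$, $g(x)$, $G(x)$ are independent. They are respectively a standard Gaussian variable, a standard Gaussian vector of $\R^n$ and a GOE matrix of size $n$. The spherical derivatives of $f$ are
\begin{equation}\label{e:jet}
\nabla f=\sqrt p\,g,\qquad \nabla^2f=\sqrt{p(p-1)}\,(G-\gamma f).
\end{equation}
Let $m(s)=\E|\det(G-s)|$. Define a probability density $\mu$ and functions $D_s$, $h$ by
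$$
\mu(s)=\frac{\1_B(s)\phi(s)m(\gamma s)}{\int_B\phi(t)m(\gamma t)\,dt},\qquad D_s(G)=\frac{|\det(G-\gamma s)|}{m(\gamma s)},\qquad h(s,G)=\frac{\mu(s)}{\phi(s)}D_s(G).
$$
Averages with respect to $\mu$ are denoted by $\langle\cdot\rangle$. By Lemma \ref{l:goe}(i), $\E D_s=1$ and $\|D_s\|_2\leq CN$. By Lemma \ref{l:goe}(iii), $\log(\phi\, m(\gamma\,\cdot))$ has slope $O(\sqrt N)$ on $[s_0-1,s_0]$, so the denominator of $\mu$ is at least $cN^{-1/2}\phi(s_0)m(\gamma s_0)$. Lemma \ref{l:goe}(ii) now gives
\begin{equation}\label{e:mu}
\mu(s)\leq N^Ce^{-\kappa(s^2-s_0^2)}\1_B(s),\qquad \langle|s|^k\rangle\leq C_kN^{k/2},\qquad \langle e^{ts^2}\rangle\leq N^Ce^{ts_0^2}\quad(0\leq t\leq\kappa/2).
\end{equation}

The Kac--Rice formula with weights \cite[Chapter 6]{AW09} says that, for every polynomial $P$ in $T$,
$$
\E[ZP]=\int_\Sp\E\big[h(f(x),G(x))\,P\,\big|\,g(x)=0\big]\,\sigma(dx).
$$
Thus $Z$ is formally the average of $w_x=\delta(g(x))\,h(f(x),G(x))$, where $\delta$ is $(2\pi)^{n/2}$ times the Dirac mass at $0$. For $\bq=(q_0,q_1,q_2)$, the Hermite component of $w_x$ of degrees $q_0,q_1,q_2$ in $f,g,G$ is
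$$
w_x^{\bq}=\frac{\He_{q_0}(f(x))}{q_0!}\;\delta^{[q_1]}(g(x))\int\He_{q_0}(s)\,D_s^{[q_2]}(G(x))\,\mu(s)\,ds .
$$
The Kac--Rice formula shows that
$$
Z^{[q]}=\sum_{q_0+q_1+q_2=q}U_\bq,\qquad U_\bq=\int_\Sp w_x^\bq\,\sigma(dx).
$$
We shall use Mehler's identities, valid for $0\leq t<1$:
\begin{equation}\label{e:mehler}
\sum_kt^k\frac{\He_k(s)^2}{k!}=\frac{e^{ts^2/(1+t)}}{\sqrt{1-t^2}},\qquad \sum_kt^k\|\delta^{[k]}\|_2^2=(1-t^2)^{-n/2}.
\end{equation}

The next lemma says that an invariant tensor has few indices in any given direction.

\begin{lem}\label{l:inv}
Let $V\in(\R^d)^{\otimes\ell}$ be $O(d)$-invariant. Fix an orthonormal basis of $\R^d$ containing a vector $e$, and let $\Pi_J$ project onto the span of the basis tensors in which $e$ occurs exactly $J$ times. Then, for $j\leq\ell$,
$$
\sum_J\binom Jj\|\Pi_JV\|^2\leq C_j\binom\ell j\,d^{-j/2}\,\|V\|^2 .
$$
\end{lem}

\begin{proof}
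The left side is the sum, over all sets of $j$ positions, of $\langle V,PV\rangle$, where $P$ applies $ee^{\top}$ in these positions and the identity elsewhere. By invariance we may replace $e$ by a uniform unit vector $\vartheta$ and take expectations. The operator $\E(\vartheta\vartheta^\top)^{\otimes j}$ has the same non-zero spectrum as the integral operator on the sphere with kernel $(\vartheta\cdot\vartheta')^j$. By Schur's test, its norm is at most $\E|\vartheta_1|^j\leq C_jd^{-j/2}$.
\end{proof}

\begin{prop}\label{p:fixed}
If $q_0+q_1+q_2=q$, then $\|U_\bq\|_2^2\leq C_q(N^{1-p/2}\log N)^q$.
\end{prop}

\begin{proof}
We start with the standard level-$k$ inequality (see \cite[Section 9.5]{OD14}). Take $t=\log N$ and let $t'$ be the conjugate exponent. H\"older's inequality and hypercontractivity give
$$
\|D_s^{[k]}\|_2^2\leq\|D_s\|_{t'}\|D_s^{[k]}\|_t\leq\|D_s\|_2^{2/t}\,t^{k/2}\,\|D_s^{[k]}\|_2 .
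$$
Hence $\|D_s^{[k]}\|_2\leq C(\log N)^{k/2}$. Together with \eqref{e:mu} and \eqref{e:mehler}, this yields
$$
\|w_x^\bq\|_2\leq C_qN^{q_0/2+q_1/4}(\log N)^{q_2/2}.
$$
View the kernels of elements of the $q$th chaos as tensors in $(\R^N)^{\otimes pq}$. The kernel of $U_\bq$ is $O(N)$-invariant. The kernel of $w_x^\bq$ lies in the range of $\Pi_J$, with $e=x$ and $J=pq_0+(p-1)q_1+(p-2)q_2$. By invariance, $\|U_\bq\|_2^2=\E[U_\bq w_x^\bq]$ for every $x$. Lemma \ref{l:inv} with $j=J$ therefore gives $\|U_\bq\|_2\leq C_qN^{-J/4}\|w_x^\bq\|_2$. It remains to note that $q_0/2+q_1/4-J/4=q(2-p)/4$.
\end{proof}

\subsection{The two-point function}

Proposition \ref{p:fixed} does not control the sum of the chaoses of high order. For this we use the second moment. Let $\nu$ be the law of $x\cdot y$ under $\sigma\otimes\sigma$. Its density is at most $C\sqrt N(1-r^2)^{(n-2)/2}$. The pairs $y=\pm x$ contribute at most $2/\E\Crt_N(u)$ to $\E Z^2$. So Kac--Rice and Theorem \ref{t:known}(i) give
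\begin{equation}\label{e:KR2}
\E Z^2=\int_{-1}^1\Psi(r)\,\nu(dr)+O(e^{-cN}),\qquad \Psi(r)=\Xi(r)\,\E_0\big[h(f(x),G(x))\,h(f(y),G(y))\big].
\end{equation}
Here $x\cdot y=r$, $\E_0$ is the expectation given $g(x)=g(y)=0$, and $\Xi(r)$ is $(2\pi)^n$ times the density of $(g(x),g(y))$ at zero.

Let $W=\{x,y\}^\perp$, and let $e$ be the unit tangent vector at $x$ pointing towards $y$. Split $g(x)=(g_x^e,g_x^W)$ accordingly. Split $G(x)$ into its entry $a_x=G(x)(e,e)$, the remaining part $v_x\in W$ of that row, and its block $G_x'$ on $W$. Do the same at $y$. The three families
$$
\mathcal S=(f(x),f(y),g_x^e,g_y^e,a_x,a_y),\qquad(g_x^W,g_y^W,v_x,v_y),\qquad(G_x',G_y')
$$
involve components of $T$ with $0$, $1$ and $2$ indices in $W$. They are therefore independent, also under $\E_0$. Direct computation gives the following covariances, coordinate by coordinate:
\begin{equation}\label{e:cov}
\begin{aligned}
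&f(x),f(y):\ r^p; && f(y),g^e_x:\ \sqrt p\,r^{p-1}\sqrt{1-r^2};\\
&g_x^e,g_y^e:\ \chi=(p-1)r^{p-2}-pr^p;\qquad && f(y),a_x:\ \sqrt{p(p-1)}\,r^{p-2}(1-r^2);\\
&g_x^W,g_y^W:\ r^{p-1}; && g_y^W,v_x:\ \sqrt{p-1}\,r^{p-2}\sqrt{1-r^2}.
\end{aligned}
\end{equation}
The entries of $G'_x$ and $G'_y$ have correlation $r^{p-2}$. Put $S=S(r)=1+r^2+\dots+r^{2p-4}$. Under $\E_0$, the vector $v_x$ has law $\mathcal N(0,\tau^2\,\mathrm{Id})$, where
\begin{equation}\label{e:tau}
\tau^2=1-\frac{(p-1)r^{2p-4}}{S},\qquad 1-Cr^2\leq\tau^2\leq\min\{1,C(1-r^2)\}.
\end{equation}
With $r=\cos t$, the function $-\chi$ is a convex combination of the functions $\cos jt$, with positive weights on $j=p$ and $j=p-2$. Hence $1-\chi^2$ is positive on $(-1,1)$ and has simple zeros at $\pm1$. Consequently
\begin{equation}\label{e:Xi}
\Xi(r)=(1-r^{2p-2})^{-\frac{n-1}2}(1-\chi^2)^{-\frac12},\qquad \Xi(r)\,\nu(dr)\leq\frac{C\sqrt N\,S^{-N/2}}{1-r^2}\,dr .
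\end{equation}
Finally, expanding along the row of $e$,
\begin{equation}\label{e:schur}
\det(G-s)=(a-s)\det(G'-s)-v^\top\mathrm{adj}(G'-s)\,v .
\end{equation}
For a GOE matrix, $a$ is centred, of variance $2$ and independent of $(v,G')$. Writing $\Delta(s)=\|\det(G-s)\|_2$, we obtain
\begin{equation}\label{e:minor}
\|\det(G'-s)\|_2\leq\Delta(s),\qquad\big\|s\det(G'-s)+v^\top\mathrm{adj}(G'-s)v\big\|_2\leq\Delta(s).
\end{equation}

The next bound is known at the exponential scale from \cite{Su17}, where the function $\eta$ below appears. We need it with a polynomial prefactor.

\begin{prop}\label{p:far}
$\Psi(r)\,\nu(dr)\leq N^Ce^{-cNr^2}dr$ on $(-1,1)$.
\end{prop}

\begin{proof}
\emph{Step 1: determinants.} Let $Y$ be the norm of the component of $T$ in $\mathrm{Sym}^p(W^\perp)$. Under $\E_0$ this component is a standard Gaussian vector of dimension at most $p+1$. The derivative of $t\mapsto f(x\cos t+e\sin t)$ vanishes at $0$ and at a second point within distance $\frac\pi2\sqrt{1-r^2}$, corresponding to $y$ or $-y$. By Taylor's formula and \eqref{e:jet}, $|a_x-\gamma f(x)|\leq C\sqrt{1-r^2}\,Y$. Also $|f(x)|\leq Y$.

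By \eqref{e:tau}, \eqref{e:schur} and \eqref{e:minor}, the $L^2$ norm of $\det(G(x)-\gamma f(x))$ over the last two families is at most $C\sqrt{1-r^2}\,(1+Y)\Delta(\gamma f(x))$. The same holds at $y$. Put $X=f(x)^2+f(y)^2$. Cauchy--Schwarz, Lemma \ref{l:goe}(i) and \eqref{e:mu} give
\begin{equation}\label{e:step1}
\Psi(r)\leq N^C\,\Xi(r)(1-r^2)\,e^{s_0^2}\,\E_0\Big[(1+Y)^2e^{\frac{\gamma^2}4(X-2s_0^2)}\1_{\{X\geq2s_0^2\}}\Big].
\end{equation}

\emph{Step 2: energies.} Replacing $y$ by $-y$ does not change $X$, $Y$ or the conditioning, so assume $r\geq0$. Under $\E_0$ the variables $(f(x)\pm f(y))/\sqrt2$ are independent. The one with the minus sign has variance at most $1$. By \eqref{e:cov}, the other has variance
$$
1+r^p-\frac{p\,r^{2p-2}(1-r^2)}{1+\chi}=\frac1{1-\eta},\qquad\text{where}\quad \eta=\frac{b(S-1)}{(1+b)(S+kb)},\quad b=r^{p-2},\quad k=p-1 .
$$
We claim that
\begin{equation}\label{e:eta}
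0\leq\eta\leq\frac{S-1}{2(k+S)}\leq\kappa\,\frac{\log S}{\log k}\leq\kappa .
\end{equation}
The arithmetic-geometric mean inequality gives $b\leq S/k\leq1$. For fixed $S$, the function $(1+b)(S+kb)/b$ decreases on $(0,S/k]$ and equals $2(k+S)$ at $b=S/k$. This proves the second inequality. For the third, recall that $\kappa=(k-1)/4k$. The difference $\kappa\log S/\log k-(S-1)/(2(k+S))$ vanishes at $S=1$ and at $S=k$. Its derivative has the sign of $(k+S)^2/S$ minus a constant, which is decreasing on $[1,k]$. So the difference is non-negative there.

It follows that $\P_0(X\geq t)\leq e^{-(1-\eta)t/2}$, and that $(1-\eta)/2-\gamma^2/4\geq\kappa/2$. The event $\{Y\leq N\}$ thus contributes at most $CN^2e^{-(1-\eta)s_0^2}$ to the expectation in \eqref{e:step1}. By H\"older's inequality, its complement contributes $O(e^{-cN^2})$. Using \eqref{e:Xi}, we get
$$
\Psi(r)\,\nu(dr)\leq N^CS^{-N/2}e^{\eta s_0^2}\,dr .
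$$
By \eqref{e:eta} and \eqref{e:uth}, $\eta s_0^2\leq(\frac12-c)N\log S$. Since $\log S\geq r^2/2$, the proof is complete.
\end{proof}

\subsection{Proof of Theorem \ref{t:red}}\label{ss:red}

Let $\Lambda\geq1$ and $M\in\{4,8,12,\dots\}$ be fixed, and set $r_N=\Lambda\sqrt{(\log N)/N}$. Split $D_s=D_s^{\leq M}+D_s^{>M}$ according to the chaos order in $G$. Let $\Psi^M$ be defined as $\Psi$, with $D_s$ replaced by $D_s^{\leq M}$ at both points. Put
$$
w_x^{M,q}=\sum_{q_0+q_1+q_2=q,\ q_2\leq M}w_x^\bq,\qquad \Psi_q^M(r)=\E\big[w_x^{M,q}w_y^{M,q}\big].
$$
In the next two lemmas, the constants $C$ do not depend on $\Lambda$, $M$ or $q$.

\begin{lem}\label{l:high}
For $|r|\leq r_N$, $\;|\Psi(r)-\Psi^M(r)|\leq C_{M,\Lambda}\,N^{C\Lambda^2-M/24}$.
\end{lem}

\begin{proof}
The difference is a sum of two terms. Each has $D^{>M}$ at one point, say $x$, and $D^\sharp\in\{D,D^{\leq M}\}$ at the other. Write $G=(a,v,G')$ and $\varrho=r^{p-2}$. Let $P'$ be the operator that multiplies Hermite monomials of degree $i$ in $G'$ by $\varrho^i$, and acts trivially on $(a,v)$. Define
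$$
F_s(a)=\|P'D_s^{>M}(a,\cdot,\cdot)\|_2,\qquad F_s^\sharp(a)=\|D_s^\sharp(a,\cdot,\cdot)\|_2,
$$
where the norms refer to the GOE law of $(v,G')$. The density of $\mathcal N(0,\tau^2\mathrm{Id})$ with respect to $\mathcal N(0,\mathrm{Id})$ is at most $\tau^{-(n-1)}\leq N^{C\Lambda^2}$. We integrate first over $(G_x',G_y')$ and then over $(v_x,v_y)$, using Cauchy--Schwarz each time. Since $\Xi(r)\leq C$, the term under study is at most
\begin{equation}\label{e:high1}
N^{C\Lambda^2}\,\E_0\Big[\frac\mu\phi(f(x))\,\frac\mu\phi(f(y))\,F_{f(x)}(a_x)\,F^\sharp_{f(y)}(a_y)\Big].
\end{equation}

\emph{Step 1: $F_s$ is small in mean square.} For $q>M$, the kernel of $D_s^{[q]}$ is an $O(n)$-invariant tensor $V\in(\R^n)^{\otimes2q}$. Its part of degree at most $q/2$ in $(a,v)$ is damped by $P'$, by a factor at most $|\varrho|^{q/2}$. The other part lies in the range of $\sum_{J\geq q/2}\Pi_J$. Apply Lemma \ref{l:inv} with $j=M/4\leq q/4$. Because $\binom{2q}j\leq8^j\binom Jj$ for $J\geq q/2$, this part has squared norm at most $C_MN^{-M/8}\|V\|^2$. Summing over $q$ and using $|\varrho|\leq r_N$, we find
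\begin{equation}\label{e:high2}
\int F_s(a)^2e^{-a^2/4}\,da\leq C_{M,\Lambda}N^{2-M/8}.
\end{equation}

\emph{Step 2: $F_s$ is small pointwise.} By \eqref{e:schur} and \eqref{e:minor}, the $L^2$-valued map $a\mapsto D_s(a,\cdot,\cdot)$ is $CN$-Lipschitz, with norm at most $CN(1+|a|)$. The map $a\mapsto D_s^{\leq M}(a,\cdot,\cdot)$ is a polynomial of degree at most $M$, whose Hermite coefficients have norm at most $CN$. Hence $F^\sharp_s(a)$, $F_s(a)$ and the Lipschitz constant of $F_s$ on $[a-1,a+1]$ are all at most $L=C_MN(2+|a|)^M$. So $F_s\geq F_s(a)/2$ on an interval of length $F_s(a)/L\leq1$ centred at $a$. By \eqref{e:high2},
$$
F_s(a)^3\leq C_{M,\Lambda}\,L\,N^{2-M/8}e^{(|a|+1)^2/4},\qquad\text{and so}\qquad F_s(a)\leq C_{M,\Lambda}N^{1-M/24}e^{a^2/10}.
$$

\emph{Step 3: integration over $\mathcal S$.} By \eqref{e:cov}, the vector $(f(x),f(y),g_x^e,g_y^e)$ has covariance $\mathrm{Id}+O(|r|)$, and the covariances of $a_x,a_y$ with $f(x),f(y)$ are $O(|r|)$. Recall that $X=f(x)^2+f(y)^2$. Under $\E_0$ and given $(f(x),f(y))$, the variables $a_x,a_y$ are thus Gaussian, with means $O(|r|\sqrt X)$ and variances at most $2$. By Cauchy--Schwarz, the conditional mean of $e^{a_x^2/10}(2+|a_y|)^M$ is at most $C_Me^{Cr^2X}$.

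Under $\E_0$, the pair $(f(x),f(y))$ has covariance $\mathrm{Id}+O(r^2)$, so its density with respect to $\phi\otimes\phi$ is at most $Ce^{Cr^2X}$. Therefore \eqref{e:high1} is at most $C_{M,\Lambda}N^{C\Lambda^2+2-M/24}\langle e^{Cr^2s^2}\rangle^2$. We conclude by \eqref{e:mu}.
\end{proof}

\begin{lem}\label{l:low}
For all $r\in(-1,1)$, $q\geq0$ and $\lambda\geq1$,
\begin{equation}\label{e:low}
|\Psi_q^M(r)|\leq N^C\lambda^{2M}\Big[C(1+Nr^2)\big(|r|+\lambda^{-1}\big)\Big]^q .
\end{equation}
Moreover, $\Psi^M(r)=\sum_{q\geq0}\Psi_q^M(r)$ for $|r|\leq r_N$.
\end{lem}

\begin{proof}
Write $(f,g^e,g^W,G)$ in standard Gaussian coordinates. Let $A$ be the cross-covariance of these vectors at $x$ and $y$, so that $\|A\|\leq1$. Let $\Gamma$ be the diagonal operator with entries $N^{-1/2}$, $\frac12$, $N^{-1/4}$, $\lambda$ on the four blocks. We bound the blocks of $\Gamma^{-1}A\Gamma^{-1}$ by \eqref{e:cov}. Those not involving $G$ are $O(N|r|^3+\sqrt Nr^2+|r|)$. Those involving $G$ are $O((1+\sqrt N|r|)/\lambda)$. Hence
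$$
\|\Gamma^{-1}A\Gamma^{-1}\|\leq C(1+Nr^2)(|r|+\lambda^{-1}).
$$
If $V_q$ is the kernel of $w^{M,q}$, then
$$
|\Psi_q^M(r)|=q!\,|\langle V_q,A^{\otimes q}V_q\rangle|\leq\|\Gamma^{-1}A\Gamma^{-1}\|^q\;q!\,\|\Gamma^{\otimes q}V_q\|^2 .
$$
By Minkowski's inequality, \eqref{e:mehler} and \eqref{e:mu},
$$
\Big(\sum_qq!\,\|\Gamma^{\otimes q}V_q\|^2\Big)^{1/2}\leq C\,\langle e^{s^2/2N}\rangle\,\Big(1-\frac1N\Big)^{-\frac{n-1}4}\lambda^M\sup_s\|D_s\|_2\leq N^C\lambda^M .
$$
This proves \eqref{e:low}.

For the last claim, replace $\delta$ by the Gaussian bump $\sum_kt^k\delta^{[k]}$, with $t<1$. The truncated weight is then in $L^2$, and the identity is Parseval's formula. Now let $t\uparrow1$. The left side converges to $\Psi^M(r)$, because $(f(x),f(y),g(x),g(y))$ is non-degenerate and $D_s^{\leq M}$ is a polynomial in $G$. The right side converges by dominated convergence, since \eqref{e:low} holds uniformly in $t$ and is summable for $\lambda=\sqrt N$.
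\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t:red}]
We choose three parameters in turn.

First choose $\Lambda$ so large that $\int_{|r|>r_N}\Psi\,d\nu=O(N^{-2p})$, and that $\int_{|r|>r_N}|\Psi_q^M|\,d\nu\leq C_{q,\Lambda}N^{-2p}$ for all $q$ and $M$. This is possible by Proposition \ref{p:far} and by \eqref{e:low} with $\lambda=1$.

Next choose $M$ so that the bound in Lemma \ref{l:high} is $O(N^{-2p})$.

Finally, \eqref{e:low} with $\lambda=\sqrt N$ gives $|\Psi_q^M(r)|\leq N^{C+M-q/3}$ for $|r|\leq r_N$. So we can choose $Q\geq2$ with $\sum_{q>Q}|\Psi_q^M(r)|=O(N^{-2p})$ on this interval.

With these choices, \eqref{e:KR2} becomes
$$
\E Z^2=\sum_{q\leq Q}\int\Psi_q^M\,d\nu+O(N^{-2p})=\sum_{q\leq Q}\Big\|\sum_{q_0+q_1+q_2=q,\ q_2\leq M}U_\bq\Big\|_2^2+O(N^{-2p}).
$$
The terms with $q\leq2$ are $\|Z^{[q]}\|_2^2$. The others are $O((N^{1-p/2}\log N)^3)$ by Proposition \ref{p:fixed}. This proves the theorem for $u\leq0$ and $u=\infty$. It also shows that $\|Z\|_2\leq C$.

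Let now $0<u<\infty$ and $u'=\min(u,E_0/2)$. The difference $\Crt_N(\infty)-\Crt_N(u)$ has the law of $\Crt_N(-u)$. Its $L^2$ norm is at most $\|\Crt_N(-u')\|_2\leq C\,\E\Crt_N(-u')$, which is at most $e^{-cN}\E\Crt_N(\infty)$ by Theorem \ref{t:known}(i). Hence
\begin{equation}\label{e:pos}
\|Z_N(u)-Z_N(\infty)\|_2\leq e^{-cN},
\end{equation}
and the theorem holds for such $u$ as well.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

\emph{Step 1: the first two projections.} Put $z=\tr G/\sqrt{2n}$, and let $G_0$ be the traceless part of $G$. Then $z$ is standard Gaussian, and $\frac12\tr G_0^2$ is an independent chi-squared variable with $d=(n-1)(n+2)/2$ degrees of freedom. Differentiating the law of $G$ under shifts by multiples of the identity and under dilations gives
\begin{gather*}
\E\big[z\,|\det(G-s)|\big]=-\sqrt{2/n}\;m'(s),\qquad \E\big[(z^2-1)\,|\det(G-s)|\big]=\tfrac2n\,m''(s),\\
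\E\big[(\tfrac12\tr G^2-d-1)\,|\det(G-s)|\big]=n\,m(s)-s\,m'(s).
\end{gather*}
Set
$$
A_0=\langle s^2-1\rangle,\qquad A_1=\Big\langle s\,\frac{m'}m(\gamma s)\Big\rangle,\qquad A_2=\Big\langle\frac{m''}m(\gamma s)\Big\rangle .
$$
By $O(n)$-invariance, the components of $w_x$ of degrees one and two are
\begin{align*}
w^{[1]}&=\langle s\rangle f-\sqrt{2/n}\,\Big\langle\frac{m'}m(\gamma s)\Big\rangle z,\\
w^{[2]}&=\frac{A_0}2(f^2-1)-\sqrt{2/n}\,A_1fz+\frac{A_2}n(z^2-1)+\frac{n-\gamma A_1-\frac2nA_2}{2d}\Big(\frac{\tr G_0^2}2-d\Big)-\frac{|g|^2-n}2 .
\end{align*}
The harmonic $f_j$ is a Laplace eigenfunction with eigenvalue $-ne_j$, where $e_j=j(j+n-1)/n\to j$. Put $t_j=(p-e_j)/\sqrt{p(p-1)}$. By \eqref{e:jet} and the formulas of Green and Bochner,
$$
z=\sqrt{\frac n2}\sum_jt_jf_j,\qquad\int|g|^2d\sigma=\sum_j\frac{ne_j}p\|f_j\|^2,\qquad\int\tr G_0^2\,d\sigma=\sum_j\frac{n(n-1)e_j(e_j-1)}{p(p-1)}\|f_j\|^2 .
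$$
We integrate $w^{[1]}$ and $w^{[2]}$ over $\Sp$. Since $t_0=\gamma$, we find
\begin{equation}\label{e:Z12}
Z^{[1]}=\Big\langle s-\gamma\frac{m'}m(\gamma s)\Big\rangle f_0=-\beta f_0,\qquad Z^{[2]}=\sum_jc_{j,N}\big(\|f_j\|^2-v_j\big).
\end{equation}
Here $\beta=\mu(s_0)$ if $u\leq0$, $\beta=0$ if $u=\infty$, $f_0=0$ if $p$ is odd, and
\begin{equation}\label{e:cjN}
c_{j,N}=\frac{A_0}2-t_jA_1+\frac{t_j^2}2A_2+\frac{n\,e_j(e_j-1)}{2(n+2)p(p-1)}\Big(n-\gamma A_1-\frac2nA_2\Big)-\frac{ne_j}{2p}\,.
\end{equation}
Two further integrations by parts in $s$ give
\begin{equation}\label{e:ibp}
\gamma A_1=s_0\beta+A_0,\qquad \gamma A_2=\beta\,\frac{m'}m(\gamma s_0)+A_1 .
\end{equation}

\emph{Step 2: asymptotics of the coefficients.} If $u=\infty$, then \eqref{e:mu} gives $A_0=O(\log N)$. By \eqref{e:ibp}, the same holds for $A_1$ and $A_2$.

If $u<0$, Lemma \ref{l:goe}(iii) gives $(\log\mu)'(s)=\sqrt N\big(\theta'(s/\sqrt N)+o(1)\big)$ uniformly on $B$, where $\theta'(s/\sqrt N)\geq\theta'(u)>0$. Hence, under $\mu$, the variable $\sqrt N(s_0-s)$ converges to an exponential variable of rate $\theta'(u)$, with convergence of densities and moments. So $\beta\sim\sqrt N\,\theta'(u)$ and $A_0\sim Nu^2$. From \eqref{e:ibp} and $\theta'(u)+u=\gamma\omega(\gamma u)$, we get $A_1/N\to u\,\omega(\gamma u)$ and $A_2/N\to\omega(\gamma u)^2$.

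In both cases, \eqref{e:cjN} yields $c_{j,N}/N\to c_j(u\wedge0)$.

If $u=0$, then $\Crt_N(0)$ evaluated at $T$ and at $-T$ add up to $\Crt_N(\infty)$ almost surely. Therefore $Z_N(0)^{[2]}=Z_N(\infty)^{[2]}$. Lemma \ref{l:goe}(iv) and dominated convergence give $\beta\to2\sqrt{\kappa/\pi}$.

\emph{Step 3: conclusion.} By Theorem \ref{t:red}, $Z-1-Z^{[1]}-Z^{[2]}$ has variance $o(N^{2-p})$. For $p\geq4$ this variance is also $o(N^{-p/2})$. We now use \eqref{e:vj} and \eqref{e:Z12}.

In case (a) with $u\leq0$ or $u=\infty$, we have $Z^{[1]}=0$. A term $j=0$ occurs in $Z^{[2]}$ only for even $p$, and it is negligible because $c_0(0)=0$. This gives (a), and the case $0<u<\infty$ follows from \eqref{e:pos}.

For even $p$, we have $v_0\sim(p-1)!!\,N^{-p/2}$ and $\Var Z^{[2]}=O(N^{2-p})$. In case (b), $\Var Z^{[1]}$ is of order $N^{1-p/2}$, so the first chaos dominates. In case (c), $\Var Z^{[1]}\sim\frac{4\kappa}\pi(p-1)!!\,N^{-p/2}$, and $4\kappa\,(p-1)!!=(p-2)(p-3)!!$. The second chaos is then negligible unless $p=4$, when $\alpha_2c_2(0)=-2$ and $c_4(0)=0$. \qed

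\appendix

\section{Ancillary results on GOE determinants}\label{s:goe}

\begin{lem}\label{l:goe}
Let $G$ be a GOE matrix of size $n=N-1$ and $m(s)=\E|\det(G-s)|$. The following estimates hold uniformly in $s,s'\in\R$.
\begin{itemize}
\item[\rm(i)] $\E\det(G-s)^2\leq CN^2m(s)^2$.
\item[\rm(ii)] $m(s)e^{-s^2/4}\leq CN\,m(s')e^{-s'^2/4}$ whenever $|s|\geq|s'|$.
\item[\rm(iii)] $m'(s)/m(s)=\sqrt N\,\omega(s/\sqrt N)+O(N^{5/12})$.
\item[\rm(iv)] The ratio $m(s)e^{-s^2/4}/m(0)$ is bounded. For each fixed $s$, it tends to $1$.
\end{itemize}
\end{lem}

\begin{proof}
\emph{Classical facts.} Let $\psi_k(s)=(2\pi)^{-1/4}(k!)^{-1/2}\He_k(s)e^{-s^2/4}$, $\psi=\psi_n$ and $K=\sum_{k\leq n}\psi_k^2$. We have $|\psi_k|\leq1$ and $\psi_k''=(s^2/4-k-\frac12)\psi_k$. Moreover, $n^{1/12}\psi(2\sqrt n+tn^{-1/6})\to\mathrm{Ai}(t)$ locally uniformly \cite[Lemma 3.7.2]{AGZ10}. The Christoffel--Darboux formula and the differential equation give
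\begin{equation}\label{e:CD}
K=\psi'^2+\Big(N-\frac{s^2}4\Big)\psi^2=\frac{\psi^2}2+\int_{|s|}^\infty\frac t2\,\psi(t)^2\,dt,\qquad K'=-\sqrt N\,\psi\,\psi_N .
\end{equation}
Let $\rho$ be the mean density of eigenvalues of a GOE matrix of size $N$, with total mass $N$. The joint law of the eigenvalues gives
\begin{equation}\label{e:rho}
\rho(s)=\frac{e^{-s^2/4}\,m(s)}{2^{1+n/2}\,\Gamma(N/2)}=b_N\,\frac{e^{-s^2/4}\,m(s)}{(2\pi)^{1/4}\sqrt{n!}},
\end{equation}
where $b_N\asymp N^{1/4}$ by Stirling's formula. By \cite[Chapter 7]{Me04},
\begin{equation}\label{e:mehta}
\rho=K+\psi R,\qquad R(s)=\frac{\sqrt N}4\int\sgn(s-t)\psi_N(t)\,dt+\frac{\1_{\{N\text{ odd}\}}}{\int\psi}\,.
\end{equation}

\emph{Bounds on $\rho$.} Since $\E\det(s-G)=\He_n(s)$, we have $\rho\geq b_N|\psi|$. For the same reason, $b_N\psi$ is the mean density of the $N$ eigenvalues counted with alternating signs. An alternating count over an interval is $0$ or $\pm1$, and the full count is $1$ for odd $N$. Hence $b_N\int\psi=1$ for odd $N$. In size $N+1$, the same argument gives $|\int_I\psi_N|\leq1/b_{N+1}$ for every interval $I$. So $|R|\leq CN^{1/4}$, and
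\begin{equation}\label{e:comp}
\rho\asymp K+N^{1/4}|\psi| .
\end{equation}
By \eqref{e:CD} and the Airy limit, $K\leq C\sqrt N$ everywhere, and $K\geq cN^{1/6}$ for $|s|\leq2\sqrt N$.

For $s\geq2\sqrt N$, the functions $\psi_k$ with $k\leq n$ are positive, decreasing and convex. The recurrence $s\psi_k=\sqrt{k+1}\,\psi_{k+1}+\sqrt k\,\psi_{k-1}$ gives, by induction, $\psi_k/\psi_{k-1}\geq1+(N-k)/N$ for $1\leq k\leq n$. Thus $\psi_{n-i}\leq e^{-i^2/4N}\psi$, and
\begin{equation}\label{e:out}
K\leq C\sqrt N\,\psi^2\qquad(|s|\geq2\sqrt N).
\end{equation}
Part (ii) follows from \eqref{e:comp}, the bounds on $K$ and this monotonicity.

\emph{Proof of (i).} Non-principal minors of $s-G$ have mean zero, as one sees by conjugating with diagonal sign matrices. Hence the $k$th chaos of $\det(s-G)$ is $(-1)^k\He_{n-k}(s)$ times the sum of the Wick-ordered principal minors of size $k$. These minors are orthogonal. Each has squared norm $\sum_{\varsigma\in\mathfrak S_k}2^{\#\mathrm{cycles}(\varsigma)}=(k+1)!$. We recover a formula that also follows from \cite{Ko08}:
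$$
\E\det(G-s)^2=n!\sum_{k=0}^n(k+1)\frac{\He_{n-k}(s)^2}{(n-k)!}\,.
$$
By \eqref{e:rho}, the ratio of this quantity to $m(s)^2$ is at most $Nb_N^2K/\rho^2$. The bounds above show that $K\leq C\rho^2$, which proves (i).

\emph{Proof of (iii).} We have $m'/m=s/2+\rho'/\rho$. By \eqref{e:CD} and \eqref{e:mehta},
$$
\rho'=-\tfrac12\sqrt N\,\psi\,\psi_N+\psi'R .
$$
The first term is $O(N^{1/4}\rho)$. For $|s|\leq2\sqrt N$ we have $|\psi'|\leq\sqrt K\leq C\rho$, so $\rho'/\rho=O(N^{1/4})$.

For $s\geq2\sqrt N$, write $\psi'R/\rho=(\psi'/\psi)(1-K/\rho)$. By \eqref{e:CD} and \eqref{e:out},
$$
\psi'/\psi=-\sqrt{s^2/4-N}+O(N^{1/4}).
$$
By convexity, \eqref{e:CD}, \eqref{e:out} and the Airy limit, $|\psi'(s)|\leq|\psi'(2\sqrt N)|\leq CN^{1/4}\psi(2\sqrt N)\leq CN^{1/6}$. Hence $|\psi'/\psi|\,K/\rho\leq CN^{1/4}|\psi'|=O(N^{5/12})$. Negative $s$ follow by symmetry.

\emph{Proof of (iv).} The values of $\psi(0)$ and $\psi'(0)$ give $K(0)\asymp\sqrt N$, and we know that $\rho\leq C\sqrt N$. On a fixed compact set, \eqref{e:CD} gives $\psi^2=O(N^{-1/2})$. So $\rho(s)=K(0)+O(1)$ there, which proves (iv).
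\end{proof}

\begin{thebibliography}{MPRW16}

\bibitem[ABC13]{ABC13} A.~Auffinger, G.~Ben Arous and J.~\v{C}ern\'y. Random matrices and complexity of spin glasses. {\em Comm. Pure Appl. Math.}, 66:165--201, 2013.

\bibitem[AGZ10]{AGZ10} G.~W. Anderson, A.~Guionnet and O.~Zeitouni. {\em An Introduction to Random Matrices}. Cambridge University Press, 2010.

\bibitem[AW09]{AW09} J.-M. Aza\"is and M.~Wschebor. {\em Level Sets and Extrema of Random Processes and Fields}. Wiley, 2009.

\bibitem[Ber02]{Be02} M.~V. Berry. Statistics of nodal lines and points in chaotic quantum billiards: perimeter corrections, fluctuations, curvature. {\em J. Phys. A}, 35:3025--3038, 2002.

\bibitem[BKL02]{BKL02} A.~Bovier, I.~Kurkova and M.~L\"owe. Fluctuations of the free energy in the REM and the $p$-spin SK models. {\em Ann. Probab.}, 30:605--651, 2002.

\bibitem[Bre19]{Br19} P.~Breiding. How many eigenvalues of a random symmetric tensor are real? {\em Trans. Amer. Math. Soc.}, 372:7857--7887, 2019.

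\bibitem[CLS26]{CLS26} W.-K. Chen, T.-L. Lu and A.~Sen. Universality of annealed complexity in the spherical pure $p$-spin model. {\tt arXiv:2610.23701}, 2026.

\bibitem[CS13]{CS13} D.~Cartwright and B.~Sturmfels. The number of eigenvalues of a tensor. {\em Linear Algebra Appl.}, 438:942--952, 2013.

\bibitem[Fyo04]{Fy04} Y.~V. Fyodorov. Complexity of random energy landscapes, glass transition, and absolute value of the spectral determinant of random matrices. {\em Phys. Rev. Lett.}, 92:240601, 2004.

\bibitem[KL01]{KL01} M.~Kratz and J.~R. Le\'on. Central limit theorems for level functionals of stationary Gaussian processes and fields. {\em J. Theoret. Probab.}, 14:639--672, 2001.

\bibitem[KM26]{KM26} P.~Kivimae and B.~McKenna. A universal lower bound for the complexity of Gaussian-divisible spin glasses. {\tt arXiv:2610.23823}, 2026.

\bibitem[K\"os08]{Ko08} H.~K\"osters. On the second-order correlation function of the characteristic polynomial of a real symmetric Wigner matrix. {\em Electron. Commun. Probab.}, 13:435--447, 2008.

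\bibitem[Meh04]{Me04} M.~L. Mehta. {\em Random Matrices}. Elsevier, third edition, 2004.

\bibitem[MPRW16]{MPRW16} D.~Marinucci, G.~Peccati, M.~Rossi and I.~Wigman. Non-universality of nodal length distribution for arithmetic random waves. {\em Geom. Funct. Anal.}, 26:926--960, 2016.

\bibitem[NP12]{NP12} I.~Nourdin and G.~Peccati. {\em Normal Approximations with Malliavin Calculus}. Cambridge University Press, 2012.

\bibitem[NPR19]{NPR19} I.~Nourdin, G.~Peccati and M.~Rossi. Nodal statistics of planar random waves. {\em Comm. Math. Phys.}, 369:99--151, 2019.

\bibitem[O'D14]{OD14} R.~O'Donnell. {\em Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem[PV20]{PV20} G.~Peccati and A.~Vidotto. Gaussian random measures generated by Berry's nodal sets. {\em J. Stat. Phys.}, 178:996--1027, 2020.

\bibitem[Sub17]{Su17} E.~Subag. The complexity of spherical $p$-spin models---a second moment approach. {\em Ann. Probab.}, 45:3385--3450, 2017.

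\bibitem[Sub23]{Su23} E.~Subag. Concentration for the zero set of large random polynomial systems. {\tt arXiv:2303.11924}, 2023.

\bibitem[Sub26]{Su26} E.~Subag. Geometry of spherical spin glasses. {\tt arXiv:2601.15966}, 2026.

\bibitem[SZ17]{SZ17} E.~Subag and O.~Zeitouni. The extremal process of critical points of the pure $p$-spin spherical spin glass model. {\em Probab. Theory Related Fields}, 168:773--820, 2017.

\bibitem[SZ21]{SZ21} E.~Subag and O.~Zeitouni. Concentration of the complexity of spherical pure $p$-spin models at arbitrary energies. {\em J. Math. Phys.}, 62:123301, 2021.

\end{thebibliography}

\end{document}
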